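# Central limit theorems for mean field optimization problems without replica symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give the edges of a complete graph or hypergraph i.i.d. log-concave weights, for example exponential or uniform ones, and consider the least weight of a copy of a prescribed template with $O(n)$ edges. We prove that this optimal value is asymptotically normal unless it is superconcentrated, provided the optimal copy uses many light edges of comparable weight. The template is otherwise arbitrary, and no form of correlation decay is assumed. For bounded-degree templates whose edge orbits have linear size, a density condition decides which alternative occurs. Local central limit theorems follow for matchings, tours, multi-index assignments, loose Hamilton cycles, factors of any fixed hypergraph, and certain expanders.

## 1. Introduction

### 1.1. Background and motivation

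In a mean field optimization problem, the edges of a complete graph carry independent random weights, and one looks for the lightest structure of a given kind. The optimal value is widely expected to have Gaussian fluctuations; see Chatterjee [5, Section 5]. The known proofs rely on special features of each problem, as in Janson's theorem [14] for the minimal spanning tree.

Cao [3] asked for a general method, and gave one for problems on sparse Erdős–Rényi graphs. It applies when the effect of changing one edge can be computed from a neighborhood of that edge. This is a form of replica symmetry, and it has to be verified from a recursion specific to the problem. By truncation, Cao also reached one mean field problem, optimal edge cover.

There has been further progress recently. Mordant [21] proved the central limit theorem for the bipartite assignment problem with uniform weights, using an exact change of variables for the dual potentials. Jing, Lam and Sen [17] treated maximum weight matching on random graphs with given degrees, and they list the non-bipartite minimum perfect matching as open. Su [23] treated planar Euclidean tours and matchings by an argument special to two dimensions.

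None of these methods covers mean field problems in general. In particular, the multi-index assignment problem is predicted to have a frozen glassy phase [20], in which local approximation should fail. For general structures, the available results concern the order of the optimal value (Frankston, Kahn, Narayanan and Park [9]) and its concentration (Larsson Danielsson [18]).

This paper proves a central limit theorem for the lightest copy of an arbitrary template. Symmetry takes the place of correlation decay.

### 1.2. Setting

Fix $k\ge2$ and $r\ge1$. The vertex set consists of $r$ color classes of size $n$, where $n$ runs through an infinite set of integers. Let $E_n$ be the set of all $k$-element sets of vertices, called edges. For directed problems, use ordered $k$-tuples of distinct vertices; nothing below changes. Let $\Gamma_n$ be the group of color-preserving permutations of the vertices.

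A *template* is a nonempty set $H_n\subseteq E_n$. Its *copies* are its images under $\Gamma_n$, and $\mathrm{Aut}(H_n)$ is its stabilizer. The weights $(w_e)_{e\in E_n}$ are i.i.d., with a fixed log-concave density $b$ on $(0,\infty)$ such that
$$b(x)\sim c\,x^{q-1}\qquad(x\downarrow0)\tag{1.1}$$
for some $c>0$ and $q\ge1$. Exponential and uniform weights have $q=1$.

Let $S_n$ be the almost surely unique copy of least total weight, and put
$$M_n=\sum_{e\in S_n}w_e,\qquad Q_n=\mathbb E\sum_{e\in S_n}w_e^2 .$$
Up to constant factors, $Q_n$ is the Efron–Stein bound for $\operatorname{Var}M_n$ (Lemma 4.1). Following [4], we call $M_n$ *superconcentrated* if $\operatorname{Var}M_n=o(Q_n)$.

We often drop the index $n$. Constants $C$ never depend on $n$, and $\asymp$ means equality up to such constants. The following observation is used throughout.

**Lemma 1.1.** *Under any $\Gamma$-invariant absolutely continuous law of the weights, every $\Gamma$-invariant function of the weights is independent of $S$. Under the i.i.d. law above, the weights have a log-concave joint density given $S=H$, and $M$ has a log-concave density.*

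*Proof.* The group permutes the events $\{S=H'\}$ transitively, which gives the first claim. Up to a null set, $\{S=H\}$ is the convex cone on which $\sum_{e\in H}w_e\le\sum_{e\in H'}w_e$ for all copies $H'$. This gives the second claim. Finally, $M$ is invariant, so its law is its conditional law given $S=H$. On that event $M$ is a linear form, and Prékopa's theorem [22] applies. ∎

## 2. Main results

Sections 2.1–2.3 state the applications, in increasing generality. Section 2.4 states the general theorems from which they follow.

We say that $M_n$ satisfies the *local CLT* if the density $f_n$ of $(M_n-\mathbb EM_n)/\sqrt{\operatorname{Var}M_n}$ obeys
$$\sup_{x\in\mathbb R}\ \exp(A|x|)\,\Big|f_n(x)-\tfrac1{\sqrt{2\pi}}\exp(-x^2/2)\Big|\longrightarrow0\qquad\text{for every }A>0 .$$
This implies convergence to $N(0,1)$ in total variation, together with all moments.

A *pattern* is a finite vertex-colored $k$-uniform hypergraph $\alpha$ with at least one edge and no isolated vertices. It has $|\alpha|$ edges, $v(\alpha)$ vertices, and density
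$$d(\alpha)=\frac{|\alpha|}{v(\alpha)-1}.$$
A *subpattern* of a hypergraph is a nonempty set of its edges, together with their vertices.

### 2.1. Matchings, tours and factors

**Theorem 2.1.** *In each problem below, $\mathbb EM_n\asymp n^{1-1/(qd)}$, $\operatorname{Var}M_n\asymp n^{1-2/(qd)}$, and $M_n$ satisfies the local CLT.*

| Problem | $d$ |
|---|---|
| Perfect matching in $K_n$ or $K_{n,n}$ | $1$ |
| Traveling salesman, undirected or directed | $1$ |
| Axial $k$-index assignment | $1/(k-1)$ |
| Perfect matching or loose Hamilton cycle in the complete $k$-uniform hypergraph | $1/(k-1)$ |
| Three-index assignment with decomposable costs [12], that is, a triangle factor of $K_{n,n,n}$ | $3/2$ |
| $F$-factor, for any fixed graph or uniform hypergraph $F$ with an edge | $\max_{\beta\subseteq F}d(\beta)$ |

For $K_{n,n}$ with uniform weights, convergence in distribution is due to Mordant [21], whose theorem also gives the limiting variance.

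### 2.2. Vertex-transitive graphs

Here $k=2$ and $r=1$.

**Theorem 2.2.** *Fix $\Delta\ge2$, and let $H_n$ be a connected, $\Delta$-regular, vertex-transitive graph on $n$ vertices. Then $\mathbb EM_n\asymp n^{1-2/(q\Delta)}$.*

*(a) If every $H_n$ contains the clique $K_\Delta$, then $\operatorname{Var}M_n\asymp(\mathbb EM_n)^2/n$ and $M_n$ satisfies the local CLT.*

*(b) If no $H_n$ contains $K_\Delta$, then $\operatorname{Var}M_n=o((\mathbb EM_n)^2/n)$.*

The case $\Delta=2$ is the traveling salesman problem. Part (a) also covers expanders, such as the cubic Cayley graphs of $\mathrm{PSL}_2$ over prime fields with the standard generators of orders two and three. Part (b) covers the square torus and the square of a Hamilton cycle.

### 2.3. Homogeneous templates

Call $(H_n)$ *homogeneous* if, for fixed $\Delta$ and $\delta>0$, each vertex lies in at most $\Delta$ edges of $H_n$, and each edge of $H_n$ has at least $\delta n$ images under $\mathrm{Aut}(H_n)$. Let $d_n$ be the largest density of a subpattern of $H_n$. Let $d_{n,j}$ be the largest density of a subpattern with at most $j$ edges.

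**Theorem 2.3.** *Let $(H_n)$ be homogeneous, and put $a_n=n^{-1/(qd_n)}$. Then $\mathbb EM_n\asymp na_n$ and $Q_n\asymp na_n^2$.*

*(a) If $(d_n-d_{n,j})\log n$ is bounded for some fixed $j$, then $\operatorname{Var}M_n\asymp na_n^2$ and $M_n$ satisfies the local CLT.*

*(b) If $(d_n-d_{n,j})\log n\to\infty$ for every fixed $j$, then $M_n$ is superconcentrated.*

Every subsequence has a further subsequence on which the hypothesis of (a) or of (b) holds.

### 2.4. The general result

We now drop all assumptions on the symmetries and degrees of the template.

**Definition 2.4.** The sequence $(H_n)$ has **Property OS** ("one scale") at scale $a_n>0$ if the following hold.

(S1) $|H_n|=O(n)$, $\ a_n\to0$, and $\ell_n:=Q_n/a_n^2\to\infty$.

(S2) $\displaystyle\lim_{R\to\infty}\limsup_{n\to\infty}\ \frac1{Q_n}\,\mathbb E\sum_{e\in S_n}w_e^2\,1\big(w_e\notin[a_n/R,\,Ra_n]\big)=0.$

Thus $Q_n$ comes from roughly $\ell_n$ edges, each of weight about $a_n$. The property says nothing about how the optimal copy reacts to perturbations.

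**Theorem 2.5.** *Assume Property OS, and let $X_n=(M_n-\mathbb EM_n)/\sqrt{Q_n}$. Then $\operatorname{Var}X_n$ is bounded, and for every $u\in\mathbb R$,*
$$\mathbb E\exp(iuX_n)-\exp\big(-\tfrac12u^2\operatorname{Var}X_n\big)\longrightarrow0 .$$
*If $\liminf_n\operatorname{Var}M_n/Q_n>0$, then $M_n$ satisfies the local CLT.*

**Remark.** The condition $\ell_n\to\infty$ cannot be dropped, since the lightest clique of fixed size has a non-Gaussian limit [11]. It also matters that the feasible solutions form one orbit of $\Gamma_n$. Take $r=2$ and allow a perfect matching of either color class. By Theorem 2.1, the fluctuations are then those of the minimum of two independent Gaussians.

The next theorem decides whether $M_n$ is superconcentrated. Put $p=a_n^q$. For any finite hypergraph $\beta$, possibly with isolated vertices, let
$$N(\beta)=n^{v(\beta)}p^{|\beta|}.$$
This is the order of the expected number of copies of $\beta$ whose weights are all $O(a_n)$. Every subsequence has a further subsequence along which
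$$N(\alpha)/\ell_n\ \text{ converges in }[0,\infty]\text{ for every pattern }\alpha.\tag{2.1}$$
Call $\alpha$ *rare*, *tight* or *abundant* according as the limit is zero, positive and finite, or infinite. Call it *critical* if it is tight and has no rare subpattern. Since $\ell_n\to\infty$ and $N$ is multiplicative over components, critical patterns are connected.

An *embedding* $\iota$ of a pattern is a color-preserving injection of its vertices into the vertex set. Let $U_n(\gamma,L)$ be the expected number of embeddings of $\gamma$ such that $\iota\gamma$ shares an edge with $S_n$ and has all its weights in $[a_n/L,La_n]$.

**Theorem 2.6.** *Assume Property OS and (2.1).*

*(a) If $\liminf_n U_n(\gamma,L)/\ell_n>0$ for some critical $\gamma$ and some $L$, then $\operatorname{Var}M_n\asymp Q_n$.*

*(b) If $U_n(\gamma,L)/\ell_n\to0$ for all critical $\gamma$ and all $L$, then $M_n$ is superconcentrated.*

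**Remark.** The proof expands $M_n$ in centered pattern counts, as in Janson's method [15], and sorts the patterns by frequency, in the spirit of Friedgut [10]. Critical patterns give Gaussian terms. The difficulty lies in disjoint unions of critical patterns, which give products of Gaussians. Their coefficients vanish if the local statistics of $S_n$ are concentrated.

We obtain this concentration from Lemma 1.1. For Gaussian spin glasses, conditioning on a sample, removing the conditioning by symmetry, and applying the Brascamp–Lieb inequality is a known device; see Aronow, Lopatto, Marinari and Parisi [1, Sections 1.3–1.4] and the work cited there. Exponential and uniform weights have no strict convexity for that inequality to use. We supply it through a convex count of critical patterns, added with a coefficient small enough that typical events stay typical (Proposition 4.4).

## 3. Applications of the general result

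In Sections 3.1 and 3.2 the templates are homogeneous, $a=n^{-1/(qd_n)}$ and $p=a^q$. Note that $|H|\asymp n$ and $1/(k-1)\le d_n\le\Delta$, so $a\to0$.

### 3.1. The order of the optimal value

**Lemma 3.1.** *(i) For each $f\in H$, we have $\mathbb E[w_f\mid S=H]\le\mathbb EM/(\delta n)$.*

*(ii) Each subpattern $J\subseteq H$ has at least $\delta n/|J|^2$ edge-disjoint images under $\mathrm{Aut}(H)$.*

*Proof.* The conditional means are constant on orbits, and by Lemma 1.1 they sum to $\mathbb EM$. This gives (i).

For (ii), take a maximal edge-disjoint family of images, of size $t$. Every image of $J$ shares an edge with this family. A uniformly random automorphism maps one given edge to another with probability at most $1/(\delta n)$. Hence $1\le t|J|^2/(\delta n)$. ∎

**Lemma 3.2.** *We have $\mathbb EM\asymp na$.*

*Proof.* For the upper bound we use [9, Theorem 1.7], which states the following. Suppose a uniformly random member of a family of $m$-element sets contains each given set $J$ with probability at most $\rho^{|J|}$. Then, for i.i.d. uniform weights on $[0,1]$, the lightest member has expected weight at most $Cm\rho$.

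Let $J\subseteq E_n$ have $v$ vertices and $s$ components. Exploring each component from a root shows that at most $(rn)^s(k\Delta)^v$ embeddings map $J$ into $H$. A uniformly random element of $\Gamma$ extends a given embedding with probability at most $(3/n)^v$. If $J$ embeds in $H$ at all, then $v-s\ge|J|/d_n$. Since $v\le k|J|$, we may take $\rho=Cp$.

Let $F$ be the distribution function of the weights, and put $u_e=\min(F(w_e),1/2)$. Choose, as a function of $u$, a copy $S'$ that minimizes $\sum_{e\in S'}u_e$. The expectation of this sum is at most $Cnp$. By (1.1), $\mathbb E[w_e\mid u]\le Cu_e^{1/q}$. Jensen's inequality now gives $\mathbb EM\le Cnp^{1/q}=Cna$.

For the lower bound, put $y=\mathbb EM/(\delta n)$. Choose $J\subseteq H$ with $d(J)=d_n$, and take $t\ge\delta n/|J|^2$ edge-disjoint images of it in $H$. Given $S=H$, their total weight is at most $2t|J|y$ with probability at least $1/2$. By Lemma 1.1, the unconditional probability that some $t$ edge-disjoint copies of $J$ are this light is at least $1/2$.

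Since $F(x)\le Cx^q$, a sum of $j$ independent weights is at most $2jy$ with probability at most
$$\exp(2j)\,\big(\mathbb E\exp(-w_e/y)\big)^j\le(Cy^q)^j .$$
There are at most $n^{v(J)t}/t!\le(3n^{v(J)}/t)^t$ families of $t$ copies. A union bound therefore gives
$$n^{v(J)-1}(Cy^q)^{|J|}\ge\frac{\delta}{6|J|^2}.$$
Taking $|J|$-th roots yields $y^q\ge p/C$. ∎

### 3.2. Proof of Theorem 2.3

*Verification of Property OS.* Given $S=H$, each $w_f$ is nonnegative and log-concave. Its third moment is therefore at most a universal constant times the cube of its mean. By Lemmas 3.1 and 3.2,
$$\mathbb E\sum_{e\in S}w_e^3\le Cna^3 .$$
Hölder's inequality gives $Q\le Cna^2$, while $Q\ge(\mathbb EM)^2/|H|$. Thus $Q\asymp na^2$ and $\ell\asymp n$. The weights below $a/R$ contribute at most $|H|a^2/R^2$ to $Q$, and those above $Ra$ contribute at most $Cna^2/R$. Hence Property OS holds.

It suffices to prove the variance statements along subsequences satisfying (2.1). Every pattern $\beta$ that embeds in $H$ has
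$$N(\beta)=n^{1+(v(\beta)-1)(1-d(\beta)/d_n)}\ge n.\tag{3.1}$$

*Part (a).* Along a further subsequence, a fixed pattern $\gamma$ embeds in every $H_n$ and has $N(\gamma)=O(n)$. It is critical by (3.1). By Lemma 3.1, $S$ contains at least $\delta n/|\gamma|^2$ edge-disjoint copies of $\gamma$.

The expected number of these with a weight above $Ra$ is at most $\mathbb EM/(Ra)\le Cn/R$. The expected number of copies of $\gamma$ in $E_n$ with all weights at most $Ra$ and some weight below $a/L$ is at most $CR^{q|\gamma|}L^{-q}n$. Choosing $R$ large and then $L\ge R$ large, we get $U_n(\gamma,L)\ge n/C$. Theorems 2.6(a) and 2.5 now apply.

*Part (b).* Fix a critical $\gamma$ and $L$. By Lemma 1.1, $U_n(\gamma,L)$ may be computed conditionally on $S=H$. Group the embeddings $\iota$ according to the nonempty set $\beta=\{e\in\gamma:\iota e\in H\}$. If $\beta$ has components $\beta_1,\dots,\beta_s$, its group contains at most $Cn^{s+v(\gamma)-v(\beta)}$ embeddings.

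With the weights on $H$ fixed, the event $\{S=H\}$ is increasing in the other weights. By Harris's inequality [13], the conditional probability that all weights on $\iota\gamma\setminus H$ are at most $La$ is at most $Cp^{|\gamma|-|\beta|}$. So the group contributes at most
$$C\,N(\gamma)\prod_{i=1}^s\frac n{N(\beta_i)} .$$
Only patterns $\beta_i$ that embed in $H$ occur. By (3.1) and the hypothesis, each factor of the product tends to zero. Hence $U_n(\gamma,L)=o(n)$, and Theorem 2.6(b) applies. ∎

### 3.3. The examples

*Proof of Theorem 2.1.* All the templates are homogeneous. Matchings and assignments are factors of a fixed colored hypergraph $F$. For a factor, $d_n$ is attained inside one copy of $F$. In a Hamilton cycle or loose Hamilton cycle, proper subpatterns have density at most $1/(k-1)$, which is the density of a single edge. The whole cycle has density $1/(k-1)+O(1/n)$. In every case Theorem 2.3(a) applies, with $a_n\asymp n^{-1/(qd)}$. ∎

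*Proof of Theorem 2.2.* Each edge orbit covers all vertices, so $(H_n)$ is homogeneous. By Mader's theorem [19], $H_n$ is $\Delta$-edge-connected. Write $\partial A$ for the edge boundary of a nonempty proper vertex set $A$. Then $A$ spans
$$\tfrac12(\Delta|A|-|\partial A|)\le\tfrac\Delta2(|A|-1)$$
edges. Hence $d_n=\frac\Delta2\cdot\frac n{n-1}$. Since $d(K_\Delta)=\Delta/2$, Theorem 2.3 gives the order of the mean and part (a).

In part (b) we have $\Delta\ge3$. By Theorem 2.3(b), it suffices to show that no set with $2\le|A|<n/2$ has $|\partial A|=\Delta$. We use the classical uncrossing argument. Take a smallest such set $A$, and suppose that an image $A'\ne A$ under an automorphism meets it. Both $|\partial(A\cap A')|+|\partial(A\cup A')|$ and $|\partial(A\setminus A')|+|\partial(A'\setminus A)|$ are at most $2\Delta$. So $A\cap A'$ and $A\setminus A'$ have exactly $\Delta$ boundary edges, and by minimality they are singletons. Then $|A|=2$ and $|\partial A|\ge2\Delta-2>\Delta$, a contradiction.

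Distinct images of $A$ are therefore disjoint, and the stabilizer of $A$ is transitive on $A$. Each vertex of $A$ has the same number $j$ of boundary edges, with $j|A|=\Delta$ and $\Delta-j\le|A|-1$. This forces $j=1$, so $A$ spans a $K_\Delta$, which was excluded. ∎

## 4. Proofs

This section proves Theorems 2.5 and 2.6, using some counting estimates from Section 5. We assume Property OS. Since it suffices to argue along subsequences, we also assume (2.1).

By (S2), $Q\le2|H|R^2a^2$ for a fixed large $R$ and all large $n$. Hence $\ell\le Cn$. It follows that if a pattern $\alpha$ has no rare subpattern, then
$$N(\beta)\ge\ell/C\quad\text{for every subhypergraph }\beta\subseteq\alpha\text{ with at least one vertex.}\tag{4.1}$$

Put $x_e=w_e/a$, and let $b_n$ be its density. For each fixed $L$,
$$b_n(x)=(1+o(1))\,p\,c\,x^{q-1}\quad\text{uniformly on }(0,L].\tag{4.2}$$
The function $\log(b_n/p)$ is concave, and it is uniformly bounded on compact subsets of $(0,\infty)$. It is therefore uniformly Lipschitz on them.

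### 4.1. Reduction to finitely many patterns

Fix an edge $e$. Let $A$ be the least weight of a copy that avoids $e$. Let $B$ be the least weight of a copy that contains $e$, not counting $w_e$. Empty minima are infinite. Put $\theta_e=(A-B)_+\in[0,\infty]$, which does not depend on $w_e$. Then $M-\min(w_e,\theta_e)$ does not depend on $w_e$, and almost surely $e\in S$ if and only if $w_e<\theta_e$. In particular,
$$\frac{\partial X}{\partial x_e}=\ell^{-1/2}\,1(e\in S).\tag{4.3}$$

Write $\operatorname{Var}_e$ for the variance in the coordinate $e$ alone.

**Lemma 4.1.** *Uniformly in $\theta\in[0,\infty]$, we have $\operatorname{Var}\min(w_e,\theta)\asymp\mathbb E[w_e^2;\,w_e<\theta]$. Consequently*
$$\operatorname{Var}M\le\sum_e\mathbb E\operatorname{Var}_eM\asymp Q .$$

*Proof.* By (1.1), both quantities in the first claim have order $\theta^{q+2}$ for $\theta$ below some small $\theta_0$. For $\theta\ge\theta_0$, both lie between positive constants. Now take $\theta=\theta_e$, sum over $e$, and use the Efron–Stein inequality [8]. ∎

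A *test function* is a function $\varphi$, which may depend on $n$, that is uniformly Lipschitz, is supported in a fixed interval $[1/L,L]$, and satisfies $\mathbb E\varphi(x_e)=0$. A *decorated pattern* is a pattern $\alpha$ with a test function $\varphi_e$ on each edge. Summing over all embeddings, define
$$Z_\alpha=N(\alpha)^{-1/2}\sum_\iota\prod_{e\in\alpha}\varphi_e(x_{\iota e}),\qquad c_\alpha=\mathbb E[XZ_\alpha].$$
Two summands are orthogonal unless they use the same edges. So $\mathbb EZ_\alpha=0$, $\|Z_\alpha\|_2\le C$ and $|c_\alpha|\le C$.

**Lemma 4.2.** *For every $\varepsilon>0$ there are a finite set $\mathcal A$ of decorated patterns and constants $\lambda_\alpha$ such that*
$$\limsup_n\Big\|X-\sum_{\alpha\in\mathcal A}\lambda_\alpha c_\alpha Z_\alpha\Big\|_2\le\varepsilon .$$

*Proof.* Let $t_e=\theta_e/a$ and $m(t)=\mathbb E[x_e^2;\,x_e<t]$, so that $\sum_e\mathbb E\,m(t_e)=\ell$. Fix $\eta>0$.

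If $t<1/R$, then $m(t)$ involves only values of $x_e$ below $1/R$. If $R\ge2$ and $t>R^2$, then (4.2) gives $m(t)\le2\,\mathbb E[x_e^2;\,R<x_e<t]$ for large $n$. By (S2), we can therefore fix $R$ such that, for large $n$,
$$\sum_e\mathbb E\big[m(t_e);\ t_e\notin[1/R,R^2]\big]\le\eta\ell.\tag{4.4}$$

Let $\nu(dx)=cx^{q-1}dx$ on $(0,\infty)$. The functions $(t-x)_+$ with $t\in[1/R,R^2]$ form a compact subset of $L^2(\nu)$. Since $\nu$ has infinite mass, the functions in $C_c^\infty(0,\infty)$ with zero $\nu$-integral are dense in $L^2(\nu)$. Choose finitely many orthonormal functions of this kind whose span approximates each such $(t-x)_+$ with squared error at most $\frac\eta2\int_0^{1/R}x^2\,d\nu$.

By (4.2), subtracting $o(1)$ multiples of a fixed bump function turns these into test functions $\varphi_1,\dots,\varphi_J$, with
$$p^{-1}\,\mathbb E[\varphi_i(x_e)\varphi_j(x_e)]\to1(i=j).\tag{4.5}$$
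Since $\min(x,t)=t-(t-x)_+$, the squared $L^2$ distance from $\min(x_e,t)$ to $\operatorname{span}\{1,\varphi_1(x_e),\dots,\varphi_J(x_e)\}$ is at most $\eta\,m(t)$, for large $n$ and all $t\in[1/R,R^2]$. For other $t$ it is at most $Cm(t)$, by Lemma 4.1.

Let $\Pi_e$ be the orthogonal projection onto this span in the coordinate $e$. These projections commute, so by (4.4),
$$\Big\|X-\Big(\prod_e\Pi_e\Big)X\Big\|_2^2\le\sum_e\|X-\Pi_eX\|_2^2\le C\eta .$$
In the Hoeffding decomposition $X=\sum_{A\subseteq E_n}X_A$, Lemma 4.1 gives
$$\sum_A|A|\,\|X_A\|_2^2=\sum_e\mathbb E\operatorname{Var}_eX\le C .$$
So the terms with $|A|>1/\eta$ have total squared norm at most $C\eta$. Hence $X$ is within $C\sqrt\eta$ of its projection onto the span of the products $\prod_{e\in A}\varphi_{j_e}(x_e)$ with $1\le|A|\le1/\eta$.

This projection is $\Gamma$-invariant. It therefore lies in the span of the $Z_\alpha$ with $\alpha\in\mathcal A$, where $\mathcal A$ contains one pattern from each isomorphism class with at most $1/\eta$ edges, decorated by $\varphi_1,\dots,\varphi_J$. By (4.5), the Gram matrix of these $Z_\alpha$ converges to the diagonal matrix with entries $|\mathrm{Aut}\,\alpha|$, where automorphisms preserve decorations. Take $\lambda_\alpha=1/|\mathrm{Aut}\,\alpha|$ and $\eta$ small. ∎

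### 4.2. The patterns that can contribute

For a test function $\varphi$, let
$$\kappa(x)=-\frac1{b_n(x)}\int_0^x\varphi(y)b_n(y)\,dy$$
on $[1/L,L]$, and let $\kappa=0$ elsewhere. The integral vanishes at both endpoints, and $\kappa'=-\varphi-\kappa\,(\log b_n)'$. So $\kappa$ is uniformly bounded and uniformly Lipschitz. Integration by parts gives $\mathbb E[g(x_e)\varphi(x_e)]=\mathbb E[g'(x_e)\kappa(x_e)]$ for Lipschitz $g$.

Fix any edge $e_0$ of a decorated pattern $\alpha$, and let $\kappa$ correspond to $\varphi_{e_0}$. By (4.3),
$$c_\alpha=\ell^{-1/2}\sum_{f\in E_n}\mathbb E\big[1(f\in S)\,Y_f\big],\qquad Y_f=\frac{\kappa(x_f)}{N(\alpha)^{1/2}}\sum_{\iota:\,\iota e_0=f}\ \prod_{e\ne e_0}\varphi_e(x_{\iota e}).\tag{4.6}$$

**Lemma 4.3.** *We have $c_\alpha\to0$ unless $\alpha$ has no rare subpattern and all its components are critical.*

*Proof.* Suppose that $\beta\subseteq\alpha$ is rare, and take $e_0\in\beta$. If $Y_f\ne0$, then $f$ lies in a copy of $\beta$ with all rescaled weights at most $L$. The expected number of such $f$ is at most $CN(\beta)$. By Cauchy–Schwarz and Lemma 5.3,
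$$|c_\alpha|\le C\,(N(\beta)/\ell)^{1/2}\to0 .$$

Suppose next that, for some edge $e_0$, all subpatterns containing $e_0$ are abundant. The expected number of $f\in S$ with $x_f\ge1/L$ is at most $L^2\ell$. By Hölder's inequality and Lemma 5.3,
$$|c_\alpha|\le C\ell^{-1/2}\ell^{3/4}\Big(\sum_f\mathbb EY_f^4\Big)^{1/4}\le C\Big(\frac{\ell}{\min_{\beta\ni e_0}N(\beta)}\Big)^{1/4}\to0 .$$

In the remaining case, no subpattern is rare and every edge lies in a tight subpattern. Such a subpattern is critical, hence connected. If two tight subpatterns $\beta,\beta'$ share a vertex, then (4.1) gives
$$N(\beta\cup\beta')=\frac{N(\beta)N(\beta')}{N(\beta\cap\beta')}\le C\ell,$$
so their union is tight. Taking successive unions shows that every component of $\alpha$ is tight, hence critical. ∎

### 4.3. Local statistics of the optimal copy

Write $x_{\iota\gamma}=(x_{\iota e})_{e\in\gamma}$. The next proposition is the central step.

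**Proposition 4.4.** *Let $\gamma$ be critical and $e_0\in\gamma$. Let $h:\mathbb R^\gamma\to\mathbb R$, which may depend on $n$, be uniformly Lipschitz and supported in $[1/L,L]^\gamma$. Then*
$$G=\frac1\ell\sum_\iota1(\iota e_0\in S)\,h(x_{\iota\gamma})$$
*satisfies $\operatorname{Var}G\to0$.*

We use the Brascamp–Lieb inequality in the following form. Let $\mu$ be a probability measure on a Euclidean space, with density proportional to $\exp(-\Phi_0-\Phi_1)$. Suppose that $\Phi_0$ is convex with values in $(-\infty,\infty]$, and that $\Phi_1\ge0$ is $C^2$ with $\nabla^2\Phi_1\ge\operatorname{diag}(\rho_i)$ for some functions $\rho_i\ge0$. If $g$ is bounded and Lipschitz, and the integrand below is bounded, then
$$\operatorname{Var}_\mu g\le\int\sum_i\frac{(\partial_ig)^2}{\rho_i}\,d\mu,\qquad\text{with }0/0=0.\tag{4.7}$$
This follows from [2, Theorem 4.1] by adding $\varepsilon|x|^2$ to the potential, approximating $\Phi_0$ from below by smooth convex functions, and passing to the limit.

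*Proof.* **Step 1: a convex count.** Put $L'=(|\gamma|+1)L+1$, and define
$$\psi(y)=\sum_{e\in\gamma}\Big(L'-y_e-\sum_{e'\in\gamma}y_{e'}\Big)_+^3,\qquad\Psi=\sum_\iota\psi(x_{\iota\gamma}).$$
The function $\psi$ is $C^2$, convex, and nonincreasing in each coordinate. On the positive orthant it is bounded, and it vanishes outside $[0,L']^\gamma$.

On $[0,L]^\gamma$ each bracket is at least $1$. So there $\psi\ge1$ and $\nabla^2\psi\ge6(I+\mathbf 1\mathbf 1^{\mathsf T})^2\ge I$. Let $D_f$ be the number of embeddings with $f\in\iota\gamma$ and $x_{\iota\gamma}\in[0,L]^\gamma$. Then
$$\nabla^2\Psi\ge\operatorname{diag}(D_f),\qquad\sum_fD_f\le|\gamma|\,\Psi,\qquad|G|\le C\Psi/\ell.\tag{4.8}$$
By Lemma 5.1, each cumulant of $\Psi$ is $O(\ell)$.

**Step 2: concentration after tilting.** Let $t=\ell^{-1/2}$, and define a new law of the weights by
$$\frac{d\mathbb P'}{d\mathbb P}=\frac{\exp(-t\Psi)}{\mathbb E\exp(-t\Psi)} .$$
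This law is $\Gamma$-invariant, and so are the functions $G$ and $\Psi$. By Lemma 1.1, conditioning on $S=H$ does not change their laws under $\mathbb P'$.

Given $S=H$, the weights have density proportional to $\exp(-\Phi_0-t\Psi)$, with $\Phi_0$ convex. On this event $G$ equals the Lipschitz function
$$g(x)=\frac1\ell\sum_\iota1(\iota e_0\in H)\,h(x_{\iota\gamma}),$$
which satisfies $|\partial_fg|\le CD_f/\ell$ almost everywhere. Also $\mathbb E'\Psi\le\mathbb E\Psi\le C\ell$, because the tilt is decreasing in $\Psi$. By (4.7) and (4.8),
$$\operatorname{Var}_{\mathbb P'}G\le\frac{C}{t\ell^2}\,\mathbb E'\Psi\le C\ell^{-1/2}.\tag{4.9}$$

**Step 3: removing the tilt.** Let $W=t(\Psi-\mathbb E\Psi)$. Then $\mathbb EW^2\le C$, and Lemma 5.2 gives $\mathbb E\exp(-W)\le C$. Hence $d\mathbb P/d\mathbb P'\le C\exp(W)$. Splitting according to whether $W>A$, and using (4.9), we get for all $A,\eta>0$
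$$\mathbb P\big(|G-\mathbb E'G|>\eta\big)\le\frac C{A^2}+\frac{C\exp(A)}{\eta^2\ell^{1/2}} .$$
Letting $n\to\infty$ and then $A\to\infty$ shows that $G-\mathbb E'G\to0$ in $\mathbb P$-probability. By (4.8), both $\mathbb E'G$ and $\mathbb EG^4$ are bounded. So the convergence also holds in $L^2(\mathbb P)$. ∎

### 4.4. Proofs of Theorems 2.5 and 2.6

**Lemma 4.5.** *If $\alpha$ is not critical, then $c_\alpha\to0$.*

*Proof.* By Lemma 4.3, we may assume that $\alpha$ has no rare subpattern and is the vertex-disjoint union of a critical pattern $\gamma$ and another pattern $\alpha'$. Take $e_0\in\gamma$, and let
$$h(y)=\kappa(y_{e_0})\prod_{e\in\gamma,\ e\ne e_0}\varphi_e(y_e).$$
For an embedding $\iota$ of $\gamma$, let $Z^\iota_{\alpha'}$ be the part of the sum $Z_{\alpha'}$ that comes from embeddings sharing a vertex with $\iota\gamma$. Since $N(\alpha)=N(\gamma)N(\alpha')$, formula (4.6) becomes
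$$c_\alpha=(\ell N(\gamma))^{-1/2}\sum_\iota\mathbb E\Big[1(\iota e_0\in S)\,h(x_{\iota\gamma})\,\big(Z_{\alpha'}-Z^\iota_{\alpha'}\big)\Big].$$

We have $\sum_\iota\mathbb E|h(x_{\iota\gamma})|\le CN(\gamma)$ and $N(\gamma)\asymp\ell$. So by Lemma 5.4, the terms containing $Z^\iota_{\alpha'}$ contribute $O(\ell^{-1/2})$. The rest equals $(\ell/N(\gamma))^{1/2}\,\mathbb E[GZ_{\alpha'}]$, with $G$ as in Proposition 4.4. This tends to zero, because $Z_{\alpha'}$ is centered and bounded in $L^2$, while $\operatorname{Var}G\to0$. ∎

Combining Lemmas 4.2 and 4.5, for every $\varepsilon>0$ we obtain a finite sum over *critical* decorated patterns,
$$T=\sum_\gamma\lambda_\gamma c_\gamma Z_\gamma,\qquad\text{such that}\qquad\limsup_n\|X-T\|_2\le\varepsilon.\tag{4.10}$$

*Proof of Theorem 2.5.* Lemma 4.1 bounds $\operatorname{Var}X$. The variable $T$ is centered, and by Lemma 5.1 its $j$-th cumulant is $O(\ell^{1-j/2})$ for $j\ge2$. The method of moments gives
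$$\mathbb E\exp(iuT)-\exp\big(-\tfrac12u^2\operatorname{Var}T\big)\to0 .$$
Replacing $T$ by $X$ changes each of the two terms by at most $|u|\,\|X-T\|_2$. Since $\varepsilon$ is arbitrary, the first assertion follows.

If $\operatorname{Var}X$ is bounded below, then the standardized $M_n$ converges in distribution to $N(0,1)$. Its density is log-concave by Lemma 1.1. When log-concave densities converge in distribution to the Gaussian density, they converge uniformly with every weight $\exp(A|x|)$, by [7, Proposition 2]. This is the local CLT. ∎

*Proof of Theorem 2.6.* For critical $\gamma$, formula (4.6) gives $|c_\gamma|\le CU_n(\gamma,L)/\ell$ for a suitable $L$. Part (b) therefore follows from (4.10).

For (a) we perturb the weights along copies of $\gamma$, an infinitesimal version of the approach to lower bounds in [6]. Take $\zeta\in C_c^\infty(0,\infty)$ with $\zeta\ge0$ and $\zeta=1$ on $[1/L,L]$. The function $\xi=-\zeta'-\zeta\,(\log b_n)'$ is uniformly bounded and compactly supported, and $\mathbb E\xi(x_e)=0$. Put
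$$T'=\sum_\iota\sum_{e_0\in\gamma}\xi(x_{\iota e_0})\prod_{e\ne e_0}\zeta(x_{\iota e}).$$
Then $\mathbb ET'=0$, and $\operatorname{Var}T'\le C\ell$ by Lemma 5.1. Integration by parts and (4.3) give
$$\mathbb E[XT']=\ell^{-1/2}\,\mathbb E\sum_\iota|\iota\gamma\cap S|\prod_{e\in\gamma}\zeta(x_{\iota e})\ge\ell^{-1/2}\,U_n(\gamma,L).$$
By Cauchy–Schwarz, $\operatorname{Var}X\ge U_n(\gamma,L)^2/(C\ell^2)$. ∎

## 5. Technical facts about pattern counts

The estimates in this section involve only the independent weights. Recall from (4.2) that $\mathbb P(x_e\le L)\le Cp$.

**Lemma 5.1.** *Let $\gamma_1,\dots,\gamma_j$ be critical. Call a tuple of embeddings linked if the copies $\iota_i\gamma_i$ are connected under the relation of sharing an edge. Write $B$ for the union of the copies. Then*
$$\sum_{\text{linked tuples}}p^{|B|}\le C\ell.\tag{5.1}$$
*Consequently, if the functions $h_i$ on the positive orthant are uniformly bounded and vanish outside $[0,L]^{\gamma_i}$, then the joint cumulant of the sums $\sum_\iota h_i(x_{\iota\gamma_i})$, $1\le i\le j$, is $O(\ell)$.*

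*Proof.* There are finitely many ways for the copies to overlap, and each way contributes at most $N(B)$. Build $B$ one copy at a time, so that each new copy meets the earlier ones. The first copy has $N\le C\ell$. Adding a copy of $\gamma_i$ that meets the current union in $\beta$ multiplies $N$ by $N(\gamma_i)/N(\beta)$, which is bounded by (4.1). This proves (5.1).

Now expand the joint cumulant by multilinearity. Tuples that are not linked contribute zero, by independence. The cumulant of a linked tuple is a fixed combination of products of moments, and each product is $O(p^{|B|})$. ∎

**Lemma 5.2.** *For $\Psi$ as in Section 4.3 and all $t\ge0$,*
$$\mathbb E\exp\big(-t(\Psi-\mathbb E\Psi)\big)\le\exp(Ct^2\ell).$$

*Proof.* We follow the proof of Janson's inequality [16]. Write $\psi_\iota=\psi(x_{\iota\gamma})$. Let $\Psi_\iota$ be the sum of those $\psi_{\iota'}$ for which $\iota'\gamma$ shares an edge with $\iota\gamma$. Given $x_{\iota\gamma}$, both $\Psi_\iota$ and $\Psi-\Psi_\iota$ are nonincreasing in the other weights, and the latter does not depend on $x_{\iota\gamma}$. For $s\ge0$, Harris's inequality gives
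$$\mathbb E[\exp(-s\Psi)\mid x_{\iota\gamma}]\ \ge\ \mathbb E[\exp(-s\Psi_\iota)\mid x_{\iota\gamma}]\ \mathbb E\exp(-s\Psi).$$
Multiply by $\psi_\iota$, use $\exp(-s\Psi_\iota)\ge1-s\Psi_\iota$, take expectations and sum over $\iota$. With (5.1), this yields
$$-\frac d{ds}\log\mathbb E\exp(-s\Psi)\ge\mathbb E\Psi-s\sum_\iota\mathbb E[\psi_\iota\Psi_\iota]\ge\mathbb E\Psi-Cs\ell .$$
Integrate over $s\in[0,t]$. ∎

**Lemma 5.3.** *For any decorated pattern $\alpha$ and any $e_0\in\alpha$, the variables in (4.6) satisfy*
$$\sum_f\mathbb EY_f^2\le C,\qquad\sum_f\mathbb EY_f^4\le\frac C{N_*},$$
*where $N_*$ is the minimum of $N(\beta)$ over the subpatterns $\beta\subseteq\alpha$ that contain $e_0$.*

*Proof.* Expand the powers into tuples of embeddings that all send $e_0$ to $f$. Test functions are centered, so a tuple contributes only if every edge of its union $B$ is covered at least twice. It then contributes $O(p^{|B|})$. For pairs, the two copies must coincide, and the first bound follows.

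For quadruples, it suffices to show that $N(\alpha)^2/N(B)\ge N_*$. Call the four copies $A_1,\dots,A_4$. For a vertex or edge $z$ of $B$, let $\mu(z)\in\{2,3,4\}$ be the number of copies containing it. Put $\omega(z)=\log n$ for vertices and $\omega(z)=\log p$ for edges.

Let $A_i^{(j)}$ consist of the elements $z$ of $A_i$ with $\mu(z)\ge j$. For $j=3,4$, this is a subhypergraph of $A_i$ containing $f$, so $N(A_i^{(j)})\ge N_*$. Therefore
$$\begin{aligned}\log\frac{N(\alpha)^2}{N(B)}&=\sum_{z\in B}\Big(\frac{\mu(z)}2-1\Big)\omega(z)=\sum_{i=1}^4\sum_{z\in A_i}\Big(\frac12-\frac1{\mu(z)}\Big)\omega(z)\\&=\sum_{i=1}^4\Big(\frac16\log N(A_i^{(3)})+\frac1{12}\log N(A_i^{(4)})\Big)\ \ge\ \log N_* .\end{aligned}$$
∎

**Lemma 5.4.** *In the setting of the proof of Lemma 4.5, $\ \mathbb E[(Z_{\alpha'}^\iota)^2\mid x_{\iota\gamma}]\le C/\ell$.*

*Proof.* Classify the embeddings of $\alpha'$ by which vertices they map into $\iota\gamma$, and by the images of those vertices. There are boundedly many classes, so it suffices to treat one. Let $\beta\subseteq\alpha'$ consist of these vertices and of the edges mapped onto edges of $\iota\gamma$.

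Given $x_{\iota\gamma}$, the factors belonging to edges of $\beta$ are bounded constants. The other factors are centered and independent of $x_{\iota\gamma}$. Two terms are therefore conditionally orthogonal unless they use the same remaining edges. Every vertex outside $\beta$ lies in a remaining edge, so each term is orthogonal to all but $O(1)$ terms of its class. The conditional second moment of the class is thus at most
$$\frac C{N(\alpha')}\,n^{v(\alpha')-v(\beta)}p^{|\alpha'|-|\beta|}=\frac C{N(\beta)}\le\frac C\ell,$$
by (4.1). ∎

## 6. Concluding remarks

Theorem 2.3(a) gives the order of the variance, but not a limiting constant or a rate of convergence. By (4.10), $\operatorname{Var}M_n/Q_n$ is approximated by quadratic expressions in the coefficients $c_\gamma$. By (4.6), these coefficients are expectations of local statistics of the optimal copy. For these problems, Cao's question about the limiting variance [3] thus reduces to the convergence of such statistics, which we have not proved.

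In the superconcentrated case we do not identify the limit law. For the square torus and the square of a Hamilton cycle we expect a Gaussian limit at a smaller scale. A proof would need a bound on the high-degree part of $M_n$ that is much sharper than Lemma 4.1.

Theorem 2.5 requires no automorphisms of the template, but we used them to verify Property OS. It would be interesting to verify it for all spanning trees of bounded degree. Finally, weights with $q<1$ are not log-concave. Proposition 4.4 does not apply to them, and we do not know whether Theorem 2.5 remains true in that range.
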